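\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\bf Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{im}
\newcommand{\kk}{\Bbbk}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\udim}{\underline{\dim}\,}

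\begin{document}

\title[Virtual semi-invariants and undecidable null cones]{Virtual semi-invariants of algebras\\ and undecidable null cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the virtual semi-invariants on the presentation spaces of an arbitrary finite dimensional algebra over an algebraically closed field of characteristic zero. They come from linear functionals on the semi-invariants of representation schemes, nilpotent ones included.

We use this to prove that null cones of non-reductive groups are undecidable. Every recursively enumerable set of natural numbers is the set of parameters at which a fixed vector leaves the null cone, in a one-parameter family of linear representations of a fixed group. Consequently no algorithm computes separating invariants for linear algebraic groups, their degrees have no computable bound, and stable base loci on smooth projective varieties are not computable.
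\end{abstract}

\maketitle
\setcounter{section}{-1}
\tableofcontents

\section{Introduction}

This paper studies the invariant theory of projective presentations and applies it to the algorithmic problems of invariant theory in general. Igusa, Orr, Todorov and Weyman \cite{IOTW} replaced the representation spaces of a quiver without oriented cycles by the \emph{presentation spaces} $\Hom(P_1,P_0)$, on which the non-reductive group $\Aut(P_0)\times\Aut(P_1)^{op}$ acts. Their Virtual First Fundamental Theorem says that the semi-invariants compatible with stabilization are spanned by the determinants $C_V(f)=\det\Hom(f,V)$. Derksen and Fei \cite{DF} carried presentation spaces and the generic decomposition over to all finite dimensional algebras, and the resulting geometry now underlies $\tau$-tilting theory \cite{AIR,AI}. Garcia \cite{Ga} compared several notions of semistability for presentations. As far as we know, the semi-invariants themselves had not been determined for algebras with relations.

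Our Virtual First Fundamental Theorem \ref{thm:FFT} does this for every finite dimensional algebra $A$. The determinants $C_V$ no longer suffice. Instead, the virtual semi-invariants of weight $d$ are the functions
\[
f\longmapsto \ell(c_f).
\]
Here $c_f$ is the determinant of $f$ on the universal module over the representation \emph{scheme} $\Rep(A,d)$, and $\ell$ is a linear functional, subject to one condition when the quiver has oriented cycles. In particular, all virtual semi-invariants of weight $d$ vanish at $f$ if $c_f$ lies in the ideal of that scheme. It is not enough for $c_f$ to lie in the radical.

The main application is the Undecidability Theorem \ref{thm:main}. Recall that the \emph{null cone} of a representation is the common zero set of its homogeneous invariants of positive degree. For each recursively enumerable set $S\subseteq\NN$ we construct a connected group $G$, a vector $f$ in a vector space $W$, and linear representations $\rho_\lambda$ of $G$ on $W$ depending polynomially on a scalar $\lambda$, all defined over $\QQ$, such that
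\[
\{\lambda \mid f \text{ is not in the null cone of }\rho_\lambda\}=S.
\]
The space $W$ is a presentation space for an algebra with three vertices.

For reductive groups, generating invariants can be computed \cite{De}. For other groups the invariant ring need not be finitely generated \cite{Na}. The standard substitute is a finite \emph{separating set}, that is, a set of invariants which distinguishes any two points that some invariant distinguishes. Such a set exists for every group, by a non-constructive argument \cite[\S2.4]{DK}. Algorithms are known for reductive groups \cite{Ke}, and \cite{DK2} treats related problems for other groups. To our knowledge the general case was open. Corollary \ref{cor:sep} shows that there is no algorithm and no computable degree bound, even when the group and the dimension of the representation are fixed. Corollary \ref{cor:base} deduces that the stable base locus of a divisor on a smooth rational projective variety cannot be computed. It was known that invariant rings can depend on arithmetic properties of parameters, for example on whether certain line bundles are torsion \cite{To}. We show that the dependence can be as complicated as the halting problem.

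Several ingredients are old. The passage from a finitely presented algebra to an algebra with three vertices follows Neeman, Ranicki and Schofield \cite{NRS}. The encoding of counter machines by semigroup relations goes back to Gurevich \cite{Gu}; see \cite{KS}. Undecidability is also known for the existence of finite quotients of groups \cite{BW} and for polynomial invariants of programs \cite{HOPW}. Encodings of this kind control only the determinants $C_V$. To control all invariants we must show that, when a machine runs forever, a single presentation $f$ satisfies $c_f=0$ on the representation schemes of all dimensions. This requires a derivation of unbounded length whose denominators stay bounded. We obtain it by replacing the powers of a matrix $y$ with the coefficients of $\adj(1-ty)$.

The paper is organized as follows. Section \ref{sec1} fixes notation and recalls the classical theorems. Section \ref{sec2} defines virtual semi-invariants and shows when an ordinary semi-invariant is virtual. Section \ref{sec3} proves the Virtual First Fundamental Theorem and an asymptotic Saturation Theorem. Section \ref{sec4} develops the calculus of bounded denominators, and Section \ref{sec5} applies it to counter machines. Section \ref{sec6} proves the Undecidability Theorem and its corollaries.

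\section{Recall: representation schemes and their semi-invariants}\label{sec1}

This section sets up our conventions and states the results on quivers that we use. The field $\kk$ is algebraically closed of characteristic zero.

\subsection{Algebras and presentations}

Let $Q$ be a finite quiver with vertex set $Q_0$, and let $A=\kk Q/I$ with $I$ admissible. The product $\beta\alpha$ of two paths means $\alpha$ followed by $\beta$. We write $e_v$ for the constant path at $v$ and $P(v)=Ae_v$.

A \emph{matrix over $A$} is a matrix $f$ whose rows are labelled by vertices $v_1,\dots,v_a$, whose columns are labelled by vertices $u_1,\dots,u_b$, and whose entries satisfy $f_{ij}\in e_{v_i}Ae_{u_j}$. It is the same thing as a homomorphism $\bigoplus P(v_i)\to\bigoplus P(u_j)$. The matrices with given labels form a \emph{presentation space}. The \emph{class} of $f$ is the vector $\theta\in\ZZ^{Q_0}$ given by
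\[
\theta_v=\#\{j\mid u_j=v\}-\#\{i\mid v_i=v\}.
\]
For a module $V$ of dimension vector $d$, the map $\Hom(f,V)$ is the block matrix
\[
f(V):\bigoplus V_{u_j}\to\bigoplus V_{v_i}
\]
obtained by letting each entry act on $V$. It is square exactly when $\theta\cdot d=0$.

\subsection{Representation schemes}

For $d\in\NN^{Q_0}$, let $\cO(\kk Q,d)$ be the polynomial ring in the entries of one generic $d_v\times d_u$ matrix for each arrow $u\to v$. Let $\cO(A,d)$ be its quotient by the ideal generated by the entries of the relations. We do not pass to the radical. The spectrum $\Rep(A,d)$ represents the functor of $A$-module structures on free modules of ranks $d_v$ over commutative $\kk$-algebras.

The group $GL(d)=\prod GL_{d_v}$ acts on this scheme. Let $\cO(A,d)_\theta$ be the space of functions $\varphi$ with $\varphi(\gamma V)=\prod\det(\gamma_v)^{-\theta_v}\varphi(V)$. If $f$ has class $\theta$ and $\theta\cdot d=0$, then the determinant of $f$ on the universal module is an element
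\[
c_f\in\cO(A,d)_\theta .
\]
Its value at a module $V$ is denoted by $C_V(f)$.

Let $S_d$ be the semisimple module of dimension vector $d$, and let $\fm\subset\cO(A,d)_0$ be the ideal of invariants vanishing at $S_d$. If $Q$ has no oriented cycles then $\fm=0$.

\subsection{The classical First Fundamental Theorem}

We need this theorem in two forms.

\begin{thm}[\cite{SV,DZ,DW}]\label{thm:classical}
For any finite quiver $Q$ and any $\theta,d$ with $\theta\cdot d=0$, the space $\cO(\kk Q,d)_\theta$ is spanned by the functions $c_f$ with $f$ of class $\theta$.
\end{thm}

Rows and columns at vertices where $d_v=0$ can be added without changing $c_f$, so there is no loss in requiring the class to be exactly $\theta$. Since $GL(d)$ is linearly reductive, the theorem also holds for $\cO(A,d)_\theta$; compare \cite{DW2}.

For the second form, suppose that $Q$ has no oriented cycles and that all coordinates of $\alpha=\sum\theta_v\,\udim P(v)$ are positive. Each $M\in\Rep(\kk Q,\alpha)$ has a canonical projective presentation $p_M$, which is a matrix of class $\theta$ depending polynomially on $M$. For $\gamma\in GL(\alpha)$ we have $p_{\gamma M}=g\,p_M\,h$, where $g,h$ are invertible matrices with scalar entries that depend only on $\gamma$.

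\begin{thm}\label{thm:classical2}
In this situation the following hold.
\begin{enumerate}
\item \cite{DW} The semi-invariants on $\Rep(\kk Q,\alpha)$ are spanned by the functions $M\mapsto C_V(p_M)$ with $\theta\cdot\udim V=0$. Different dimension vectors $\udim V$ give different characters of $GL(\alpha)$.
\item \cite[\S4.1]{IOTW} The matrices $g\,p_M\,h$, with $M$ arbitrary and $g,h$ invertible over $\kk Q$, are dense in their presentation space.
\end{enumerate}
\end{thm}

\section{Define: virtual semi-invariants of an algebra}\label{sec2}

We state the definition of \cite{IOTW} for an arbitrary algebra, in a form which keeps track of signs. We then compare virtual semi-invariants with semi-invariants on a single presentation space.

\subsection{Virtual semi-invariants}

For an invertible matrix $g$ over $A$ put $\chi_d(g)=\det g(S_d)$. The row labels of $g$ may be any rearrangement of its column labels.

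\begin{defn}
A polynomial function $s$ on a presentation space is a \emph{semi-invariant of weight $d$} if
\begin{equation}\label{eq:si}
s(gfh)=\chi_d(g)\chi_d(h)s(f)
\end{equation}
for all invertible $g,h$ preserving that space. A \emph{virtual semi-invariant} of class $\theta$ and weight $d$ is a function $s$ on all matrices of class $\theta$ such that
\begin{enumerate}
\item $s$ is polynomial on each presentation space;
\item \eqref{eq:si} holds whenever $g,h$ are invertible and the product is defined;
\item $s(f\oplus e_v)=s(f)$ for all vertices $v$.
\end{enumerate}
These functions form a vector space $SI^{vir}(A,\theta)_d$.
\end{defn}

Scalar matrices show that this space is zero unless $\theta\cdot d=0$. When $\theta\cdot d=0$, it contains $C_V$ for every $V$ of dimension vector $d$.

Let $R$ be a presentation space, and let $R^+$ be obtained from it by adding a row and a column with the same label $v$. A general element of $R^+$ has an invertible corner entry $r$, and so it factors as
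\begin{equation}\label{eq:schur}
F=\begin{pmatrix}a&b\\ c&r\end{pmatrix}
=\begin{pmatrix}1&b\\ 0&r\end{pmatrix}
\begin{pmatrix}f&0\\ 0&1\end{pmatrix}
\begin{pmatrix}1&0\\ r^{-1}c&1\end{pmatrix},
\qquad f=a-br^{-1}c .
\end{equation}
This is the factorization used in the Stability Theorem of \cite{IOTW}.

\begin{lem}\label{lem:det}
A virtual semi-invariant which vanishes on one presentation space of its class is zero.
\end{lem}

\begin{proof}
Vanishing passes from $R^+$ to $R$ by definition, and from $R$ to $R^+$ by \eqref{eq:schur}. It is unaffected by reordering the labels. These operations connect any two presentation spaces of the same class.
\end{proof}

\subsection{Extension of semi-invariants}

\begin{prop}\label{prop:ext}
Suppose that every vertex labels at least one row or column of the presentation space $R$. Then every semi-invariant $s$ of weight $d$ on $R$ extends to a virtual semi-invariant of weight $d$.
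\end{prop}

\begin{proof}
We first extend $s$ to $R^+$. Write $\chi=\chi_d$, abbreviate \eqref{eq:schur} as $F=\sigma(f\oplus1)\tau$, and define a rational function on $R^+$ by
\[
s^+(F)=\chi(\sigma)\chi(\tau)s(f)=\chi(r)s(f).
\]

We claim that $s^+$ satisfies \eqref{eq:si}. Let $g_0Fh_0=\sigma'(f'\oplus1)\tau'$ be the factorization of a translate of $F$. Then $g(f\oplus1)=(f'\oplus 1)h$, where $g=\sigma'^{-1}g_0\sigma$ and $h=\tau'h_0^{-1}\tau^{-1}$. In blocks this reads
\[
g_{11}f=f'h_{11},\qquad g_{12}=f'h_{12},\qquad g_{21}f=h_{21},\qquad g_{22}=h_{22}.
\]
For $g_0=1$ and $h_0=1$ we have $g=1$. Hence $g_{22}$ is invertible for a general triple $(g_0,F,h_0)$. The Schur complements $\bar g=g_{11}-g_{12}g_{22}^{-1}g_{21}$ and $\bar h=h_{11}-h_{12}h_{22}^{-1}h_{21}$ then satisfy $\bar gf=f'\bar h$. Thus $\chi(\bar g)s(f)=\chi(\bar h)s(f')$. Multiplying by $\chi(g_{22})$ gives $\chi(g)s(f)=\chi(h)s(f')$, which is the claim.

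The function $s^+$ is regular where $r$ is invertible. By the claim, it is regular wherever some entry with row and column label $v$ is invertible. The hypothesis gives at least two such entries, so the remaining set has codimension at least two. Therefore $s^+$ is a polynomial.

By \eqref{eq:schur}, $s^+$ is the only semi-invariant of weight $d$ with $s^+(f\oplus1)=s(f)$. Repeating the construction, and using \eqref{eq:si} for permutation matrices, we obtain semi-invariants on all larger presentation spaces. Uniqueness makes them compatible. For any other matrix of the same class, define $s$ by first adding a large identity matrix.
\end{proof}

\section{Relate: virtual semi-invariants and representation schemes}\label{sec3}

In this section we determine all virtual semi-invariants. The first step of the proof recovers the theorem of \cite{IOTW}, and the other two steps add relations and oriented cycles.

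\subsection{Virtual First Fundamental Theorem}

\begin{thm}[Virtual First Fundamental Theorem]\label{thm:FFT}
Let $A=\kk Q/I$ be any finite dimensional algebra, and let $\theta\cdot d=0$. Sending $\ell$ to the function $f\mapsto\ell(c_f)$ gives an isomorphism
\[
\bigl(\cO(A,d)_\theta/\fm\,\cO(A,d)_\theta\bigr)^*\ \cong\ SI^{vir}(A,\theta)_d .
\]
\end{thm}

\begin{proof}
The element $c_f$ depends polynomially on $f$, and $c_{f\oplus e_v}=c_f$. For invertible $g,h$ we have $c_{gfh}=c_gc_fc_h$ and $c_g-\chi_d(g)\in\fm$. So the map is well defined. It is injective by Theorem \ref{thm:classical}. We show in three steps that each $s\in SI^{vir}(A,\theta)_d$ is in its image.

\smallskip
\underline{Step 1.} \emph{$A=\kk Q$, where $Q$ has no oriented cycles.}

Suppose first that all coordinates of $\alpha=\sum\theta_v\,\udim P(v)$ are positive. The function $M\mapsto s(p_M)$ transforms under $GL(\alpha)$ by the same character as $M\mapsto C_V(p_M)$ for $\udim V=d$. By Theorem \ref{thm:classical2}(1), $s$ agrees on all $p_M$ with a linear combination $\sum a_iC_{V_i}$, where $\udim V_i=d$. By Theorem \ref{thm:classical2}(2) and Lemma \ref{lem:det}, $s=\sum a_iC_{V_i}$. Thus $\ell$ can be taken to be a combination of evaluations.

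For general $\theta$, add a new vertex $\infty$ with one arrow to each old vertex. Put $d_\infty=0$, and take $\theta_\infty$ so large that the new vector $\alpha$ is positive. Deleting the rows and columns labelled $\infty$ respects products of matrices. Composing $s$ with this deletion gives a virtual semi-invariant for the new quiver. It is a combination of functions $C_{V_i}$ with $V_i$ supported on $Q$, and hence so is $s$.

\smallskip
\underline{Step 2.} \emph{$Q$ has no oriented cycles.}

Pull $s$ back to $\kk Q$. By Step 1, $s(f)=\ell(c_f)$ for a functional $\ell$ on $\cO(\kk Q,d)_\theta$. We must show that $\ell$ kills every $\varphi\in\cO(\kk Q,d)_\theta$ lying in the ideal $\fa$ of $\Rep(A,d)$.

Choose generators $r_j\in e_{v_j}\kk Qe_{u_j}$ of $I$, and form $Q^+$ by adding arrows $\beta_j:u_j\to v_j$. The substitution $\beta_j\mapsto r_j$ gives an equivariant surjection $\cO(\kk Q^+,d)\to\cO(\kk Q,d)$. It maps the ideal generated by the entries of the $\beta_j$ onto $\fa$. By linear reductivity, $\varphi$ lifts to an element of that ideal lying in $\cO(\kk Q^+,d)_\theta$. By Theorem \ref{thm:classical} the lift has the form $\sum a_ic_{F_i}$.

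Let $F_i'$ and $F_i''$ be obtained from $F_i$ by the substitutions $\beta_j\mapsto r_j$ and $\beta_j\mapsto 0$. Then $\sum a_ic_{F_i'}=\varphi$ and $\sum a_ic_{F_i''}=0$. The matrices $F_i'$ and $F_i''$ have the same image over $A$, so
\[
\ell(\varphi)=\sum a_is(F_i')=\sum a_is(F_i'')=\ell(0)=0 .
\]

\smallskip
\underline{Step 3.} \emph{The general case.}

Let $A^\sharp$ be the algebra of lower triangular $3\times3$ matrices over $A$ whose diagonal entries lie in $\bigoplus\kk e_v$. Its quiver has vertices $(v,i)$, with \emph{level} $i\in\{0,1,2\}$, and has no oriented cycles. Forgetting levels turns a matrix over $A^\sharp$ into a matrix over $A$ and respects products. Invertible matrices over $A^\sharp$ are block triangular with respect to levels. Hence $s$ pulls back to a virtual semi-invariant of weight $d^\sharp=(d,d,d)$ in each class lying over $\theta$.

For $a\in A$ write $a_{ij}$ for the copy of $a$ in position $(i,j)$. Let $z$ and $z'$ be the matrices by which $1_{10}$ and $1_{21}$ act between the levels of the universal module, and put $\Delta=\det(z'z)$. We have $a_{21}b_{10}=1_{21}(ab)_{10}$. After inverting $\Delta$, this identity shows that $a\mapsto z^{-1}a_{10}$ is an $A$-module structure. We obtain a homomorphism
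\[
\cO(A,d)\to\cO(A^\sharp,d^\sharp)[\Delta^{-1}].
\]
It sends $c_f$ to $c_{f_{10}}$ times a unit that depends only on the row labels of $f$.

Suppose that $\sum a_ic_{f_i}=0$ in $\cO(A,d)_\theta$. We claim that $\sum a_is(f_i)=0$. Stabilizing and reordering change $c_f$ and $s(f)$ by the same sign, so we may assume that the $f_i$ have the same labels. Then $\Delta^N\sum a_ic_{(f_i)_{10}}=0$ in $\cO(A^\sharp,d^\sharp)$ for some $N$. Now $\Delta^N=c_E$, where $E$ is a diagonal matrix with entries $(e_v)_{20}$. So $\sum a_ic_{(f_i)_{10}\oplus E}=0$. Forgetting levels turns $E$ into an identity matrix, and Step 2 gives the claim.

By the claim and Theorem \ref{thm:classical}, there is a functional $\ell$ on $\cO(A,d)_\theta$ with $s(f)=\ell(c_f)$. The ring $\cO(A,d)_0$ is spanned by the $c_g$ with $g$ of class $0$. Invertible matrices are dense in these presentation spaces, so they suffice to span. For invertible $g$ we have
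\[
\ell(c_fc_g)=s(f\oplus g)=c_g(S_d)\,\ell(c_f).
\]
Therefore $\ell$ vanishes on $\fm\,\cO(A,d)_\theta$.
\end{proof}

\subsection{Virtual Saturation Theorem}

Recall that a module $V$ is \emph{$\theta$-semistable} if $\theta\cdot\udim V=0$ and $\theta\cdot\udim V'\le0$ for all submodules $V'$. The Virtual Saturation Theorem of \cite{IOTW} has the following asymptotic form for arbitrary algebras.

\begin{cor}
The space $SI^{vir}(A,m\theta)_d$ is nonzero for infinitely many $m\ge1$ if and only if there is a $\theta$-semistable module of dimension vector $d$.
\end{cor}

\begin{proof}
We may assume that $\theta\cdot d=0$. By King's criterion \cite{Ki} and Theorem \ref{thm:classical}, $V$ is $\theta$-semistable exactly when $C_V(f)\ne0$ for some $f$ of class $m\theta$ with $m\geq 1$. In that case $C_V$ is also nonzero on direct sums of copies of $f$. If there is no such $V$, then every homogeneous element of positive degree in the finitely generated algebra $\bigoplus_{m\ge0}\cO(A,d)_{m\theta}$ is nilpotent. So $\cO(A,d)_{m\theta}=0$ for large $m$, and Theorem \ref{thm:FFT} applies.
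\end{proof}

For the rest of the paper we fix the presentation and let the weight grow.

\section{Algebras with three vertices and bounded denominators}\label{sec4}

We attach a finite dimensional algebra to a finitely presented one. We then develop rules for proving that a determinant vanishes on its representation schemes in all dimensions at once.

\subsection{The algebra $A(\Gamma)$}

Let $\Gamma$ be an algebra given by a finite set $\cX$ of generators and finitely many relations
\[
r=\sum_{x,y\in\cX} \kappa_{xy}\,xy+\sum_{x\in\cX}\kappa_x\,x ,\qquad \kappa_{xy},\kappa_x\in\kk .
\]
Let $Q$ have vertices $0,1,2$. Its arrows $0\to1$ are $z$ and the $x\in\cX$. Its arrows $1\to2$ are $z'$ and copies $x'$ of the $x\in\cX$. Define $A(\Gamma)$ to be the quotient of $\kk Q$ by the relations
\[
x'z-z'x\quad(x\in\cX),\qquad\qquad \tilde r=\sum \kappa_{xy}\,x'y+\sum \kappa_x\,z'x .
\]
Put $\delta=(1,1,1)$. A $\Gamma$-module of dimension $d$ gives an $A(\Gamma)$-module of dimension vector $d\delta$, on which $z$ and $z'$ act as the identity and $x'$ acts as $x$.

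For a chosen generator $w\in\cX$ and $N\geq 1$ we consider the presentation
\begin{equation}\label{eq:f}
f_N=\diag(w,z'z,\dots,z'z):\ P(1)\oplus P(2)^N\to P(0)^{N+1}.
\end{equation}
If $w$ acts invertibly on a $\Gamma$-module $V$, then $C_V(f_N)\neq0$.

\begin{eg}\label{eg}
Let $\Gamma=\kk[w]/(w^2)$. The function $c_{f_1}$ is nonzero on $\Rep(A(\Gamma),\delta)$, since it has value $\epsilon$ at the $\kk[\epsilon]/(\epsilon^2)$-point $z=z'=1$, $w=w'=\epsilon$. By Theorem \ref{thm:FFT}, some virtual semi-invariant of weight $\delta$ does not vanish at $f_1$.

Suppose that $f_1(V)$ is invertible. Then $w,z,z'$ are invertible on $V$. The relation $w'w=0$ gives $w'=0$ on $V$, and then $z'w=w'z$ forces $V=0$. So the determinants $C_V$ neither span the virtual semi-invariants nor define the null cone.
\end{eg}

\subsection{Bounded and negligible families}

We now allow the coefficients of the relations to depend on a parameter $\lambda\in\kk$, keeping $\cX$ fixed, and we write $\Gamma_\lambda$. For an integer $d\ge1$ let $\cP_d=\cO(\kk Q,d\delta)[t]$, where $t$ is an additional variable. Let $\fa_{d,\lambda}\subset\cP_d$ be the ideal generated by the entries of the relations of $A(\Gamma_\lambda)$. We use the same letter for an arrow and its generic matrix, and put
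\[
\Delta=\det(z'z),\qquad \hat x=z^{-1}x\quad(x\in\cX).
\]
The assignment $x\mapsto\hat x$ extends to a homomorphism $u\mapsto\hat u$ from the free algebra $\kk[t]\langle\cX\rangle$ to $d\times d$ matrices over $\cP_d[\Delta^{-1}]$.

\begin{defn}
A \emph{family} is a collection of elements of the rings $\cP_d[\Delta^{-1}]$, indexed by a set of tuples $(d,\lambda,\dots)$. It is \emph{bounded} if there is one integer $N$ such that $\Delta^N\varphi\in\cP_d$ for every member $\varphi$. It is \emph{negligible} if there is one integer $N$ such that $\Delta^N\varphi\in\fa_{d,\lambda}$ for every member $\varphi$. A family of matrices is bounded or negligible if the family of all their entries is. We write $U\equiv U'$ if $U-U'$ is negligible.
\end{defn}

The exponent $N$ must be independent of $d$, of $\lambda$ and of all other indices. The following rules are immediate, and we use them without comment.
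\begin{enumerate}
\item Sums and products of two bounded families are bounded. The product of a bounded family and a negligible family is negligible. The same holds for matrix products.
\item The $\kk$-linear combinations of members of one bounded family, taken with the same $d$ and $\lambda$, form a bounded family. The number of terms is unrestricted. The same holds for negligible families.
\item Both properties are preserved by extracting coefficients of powers of $t$, by differentiating in $t$, and by setting $t=1$.
\end{enumerate}
Each fixed $u\in\kk[t]\langle\cX\rangle$ gives a bounded family $\hat u$. The family of all powers $\hat x^m$ is not bounded.

\begin{lem}\label{lem:rel}
Each defining relation $r$ of $\Gamma_\lambda$ satisfies $\hat r\equiv0$.
\end{lem}

\begin{proof}
We have $\hat r=(z'z)^{-1}\bigl(\tilde r-\sum\kappa_{xy}(x'z-z'x)z^{-1}y\bigr)$, so $N=2$ works.
\end{proof}

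\begin{lem}\label{lem:minors}
Fix $u,u'\in\kk[t]\langle\cX\rangle$.
\begin{enumerate}
\item The minors of $\hat u$, of all sizes, form a bounded family. In particular $\adj(\hat u)$ is bounded.
\item If $\hat u\equiv\hat u'$ on some set of indices, then $\det\hat u\equiv\det\hat u'$ on that set.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Matrices over $\cP_d$ have bounded minors. So does $z^{-1}$: by Jacobi's formula each of its minors is, up to sign, a minor of $z$ divided by $\det z$. A minor of $UU'$, of $U+U'$ or of the block matrix $(U\ U')$ is a signed sum of products of one minor of $U$ and one minor of $U'$. So these operations preserve boundedness of minors. The matrix $\hat u$ is built by a fixed number of them.

(2) Replace the columns of $\hat u$ by those of $\hat u'$ one at a time, and expand each difference of determinants along the replaced column. This writes $\det\hat u-\det\hat u'$ as a signed sum of products of an entry of $\hat u-\hat u'$ and a minor of $(\hat u\ \hat u')$.
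\end{proof}

\subsection{Bounded substitutes for powers}

For $y\in\cX$ define matrices $\hat y^{[m]}$, $m\ge0$, by
\[
\adj(1-t\hat y)=\sum_{m\ge0}\hat y^{[m]}t^m .
\]
They commute with $\hat y$. We have $\hat y^{[0]}=1$, and $\hat y^{[m]}=0$ for $m\ge d$. By Lemma \ref{lem:minors} they form a bounded family, with $m$ as one of the indices.

\begin{prop}\label{prop:powers}
Suppose that $ab=y$ and $ba=2y$ are among the relations of $\Gamma_\lambda$, where $a,b,y\in\cX$. Then the following congruences hold, with $m$ as an index.
\begin{enumerate}
\item $\det(1-t\hat y)\equiv1$ and $\det\hat y\equiv0$.
\item $\hat y^{[m]}\hat y\equiv\hat y^{[m+1]}$.
\item If $U$ is a bounded family with $U\hat y\equiv\hat yU$, then $U\hat y^{[m]}\equiv\hat y^{[m]}U$.
\item If $U$ is a bounded family with $U\hat y-\hat yU\equiv\hat y$, then $U\hat y^{[m]}-\hat y^{[m]}U\equiv m\,\hat y^{[m]}$.
\end{enumerate}
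\end{prop}

\begin{proof}
By Lemmas \ref{lem:rel} and \ref{lem:minors},
\[
\det(1-t\hat y)\equiv\det(1-t\hat a\hat b)=\det(1-t\hat b\hat a)\equiv\det(1-2t\hat y).
\]
Compare the coefficients of $t^j$ and divide by $1-2^j$. This shows that the coefficients of $\det(1-t\hat y)$ with $j\ge1$ form a negligible family. The coefficient of $t^d$ is $\pm\det\hat y$, so (1) follows.

Put $L=1-t\hat y$ and $T=\adj(L)$. By (1), $TL=LT\equiv1$, and comparing coefficients gives (2). For any bounded $U$ we obtain
\[
UT-TU\equiv T(LU-UL)T=t\,T(U\hat y-\hat yU)T .
\]
This proves (3). Differentiating $LT\equiv1$ and multiplying by $T$ gives $\partial T/\partial t\equiv T\hat yT$. Under the hypothesis of (4) we therefore have $UT-TU\equiv t\,\partial T/\partial t$, which proves (4).
\end{proof}

\section{The algebras of a counter machine}\label{sec5}

Fix a recursively enumerable set $S\subseteq\NN$. We construct algebras $\Gamma_\lambda$ with a generator $w$. For $\lambda\in S$ it acts invertibly on some nonzero finite dimensional module. For $\lambda\notin S$ its determinant is negligible.

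\subsection{Counter machines}

A \emph{counter machine} has $r$ counters and finitely many states, including an initial state $q_0$ and a halting state. A \emph{configuration} is a pair $(q;m)$ with $q$ a state and $m\in\NN^r$. Each non-halting state $q$ comes with an index $i$, two states $q^+,q^-$ and two vectors $\mu^+,\mu^-\in\NN^r$. One step of the machine is
\[
(q;m)\longmapsto
\begin{cases}
(q^+;\,m-\varepsilon_i+\mu^+)&\text{if }m_i>0,\\
(q^-;\,m+\mu^-)&\text{if }m_i=0,
\end{cases}
\]
where $\varepsilon_i$ is the $i$-th unit vector. This format includes the usual instructions for incrementing and conditionally decrementing a counter.

\begin{lem}\label{lem:machine}
There is a counter machine with the following properties.
\begin{enumerate}
\item Started at $(q_0;n\varepsilon_1)$, it halts if and only if $n\in S$.
\item Every step preserves $m_1+m_2$ and increases $m_r$ by $1$.
\end{enumerate}
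\end{lem}

\begin{proof}
There is a counter machine which, started with $n$ in one counter and $0$ in the others, halts exactly when $n\in S$ \cite{Mi}. Number its counters $3,\dots,r-1$, with the input in counter $3$. Add a new initial state $q_0$ with $i=1$, $q_0^+=q_0$, $\mu^+=\varepsilon_2+\varepsilon_3$ and $\mu^-=0$, and let $q_0^-$ be the old initial state. Finally add $\varepsilon_r$ to all the vectors $\mu^\pm$.
\end{proof}

We fix such a machine and call counter $r$ the \emph{clock}.

\subsection{Generators and relations}

The algebra $\Gamma_\lambda$ has as generators the states $q$, together with
\[
x_1,\dots,x_r;\qquad y_i,\ a_i,\ b_i\quad(0\le i\le r);\qquad \xi_0,\ \xi,\ \eta_0,\ \eta,\ h,\ p,\ w .
\]
Write $y^\mu=y_1^{\mu_1}\cdots y_r^{\mu_r}$. The relations are the following.
\begin{enumerate}
\item[(R1)] $x_ix_j=x_jx_i$, \ $x_iy_j=y_jx_i$, \ $y_iy_j=y_jy_i$ for distinct $i,j\in\{1,\dots,r\}$.
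\item[(R2)] $y_iq=y^{\mu^+}q^+$ and $x_iq=x_iy^{\mu^-}q^-$ for each non-halting state $q$, with its data $i,q^\pm,\mu^\pm$.
\item[(R3)] $a_ib_i=y_i$ and $b_ia_i=2y_i$ for $0\le i\le r$.
\item[(R4)] $\xi=\xi_0x_1\cdots x_r$, \ $\eta=q_0\eta_0$, \ $p=\eta+y_1p$, \ $w=y_0+\xi p$.
\item[(R5)] $hy_1-y_1h=y_1$, \ $h\eta=0$, \ $\xi h=\lambda\xi$.
\end{enumerate}
The word $x_1\cdots x_ry^mq$ stands for the configuration $(q;m)$. Relations (R1) and (R2) run the machine, (R3) makes the $y_i$ nilpotent in finite dimensions, and (R5) selects the input $\lambda$.

Some words in (R2) and (R4) have length greater than two. For each initial segment of such a word of length at least two, we add a generator and a relation expressing it as the preceding segment times one letter. All relations then have the form required in Section \ref{sec4}. Each original relation follows from the new ones by a fixed finite computation. So by Lemma \ref{lem:rel}, (R1)--(R5) hold as congruences for the matrices with hats.

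\subsection{Parameters in $S$}

\begin{prop}\label{prop:halt}
If $n\in S$, then $\Gamma_n$ has a nonzero finite dimensional module on which $w$ is invertible.
\end{prop}

\begin{proof}
Let $\mathcal M$ be the monoid generated by $x_i,y_i$ $(1\le i\le r)$ and the states, subject to (R1) and (R2). Let $\omega=x_1\cdots x_ry_1^nq_0\in\mathcal M$.

\smallskip
\underline{Claim.} \emph{Only finitely many words represent $\omega$. Each of them contains exactly $n$ letters from $\{y_1,y_2\}$.}

Call a word \emph{admissible} if its last letter is its only state, each $x_i$ occurs exactly once, and no $y_i$ stands to the left of $x_i$. An admissible word determines a configuration $(q;m)$, where $m_i$ counts the letters $y_i$. Relations (R1) preserve admissibility and the configuration. A relation (R2), used in either direction, changes the end of the word and preserves admissibility. The two configurations then differ by one step of the machine, because an admissible word ending in $y_iq$ has $m_i>0$ and one ending in $x_iq$ has $m_i=0$.

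So every word representing $\omega$ is admissible, and its configuration is joined to $(q_0;n\varepsilon_1)$ by forward and backward steps. Since the machine is deterministic, all these configurations lead to the same halting configuration. The number of steps needed is at most the final value of the clock, and a configuration has only finitely many predecessors. Hence there are finitely many such configurations, and finitely many words. They all have $m_1+m_2=n$ by Lemma \ref{lem:machine}(2). This proves the claim.

\smallskip
The elements of $\mathcal M$ which are not factors of $\omega$ span an ideal of $\kk\mathcal M$. Let $V$ be the quotient, viewed as a left module. By the claim, $V$ is finite dimensional, the operators $y_1,\dots,y_r$ are nilpotent, and $y_1^{n+1}=0$ on $V$. Let $\tau\in V^*$ be the coefficient of $\omega$, and put $\psi=\tau\circ x_1\cdots x_r$. The claim also gives
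\begin{equation}\label{eq:dual}
\psi(y_1^mq_0)=\begin{cases}1&\text{if }m=n,\\0&\text{otherwise.}\end{cases}
\end{equation}

We now define the remaining operators. Let $y_0$ be a single nilpotent Jordan block on $V$. Choose $\alpha\in V$ and $\beta\in V^*$ such that $y_0+\alpha\otimes\beta$ is a cyclic permutation matrix, where $\alpha\otimes\beta$ denotes the operator $v\mapsto\beta(v)\alpha$. Put
\[
\xi_0=\alpha\otimes\tau,\quad \xi=\alpha\otimes\psi,\quad \eta_0=1\otimes\beta,\quad \eta=q_0\otimes\beta,\quad p=(1-y_1)^{-1}\eta .
\]
By \eqref{eq:dual}, $\xi p=\alpha\otimes\beta$. So $w=y_0+\xi p$ is invertible, and (R4) holds.

A nilpotent operator is conjugate to its double. Choose $g_i$ with $g_i^{-1}y_ig_i=2y_i$, and put $a_i=y_ig_i$ and $b_i=g_i^{-1}$. Then (R3) holds.

By \eqref{eq:dual} and $y_1^{n+1}=0$, there is a decomposition into $y_1$-stable subspaces
\[
V=\langle q_0,y_1q_0,\dots,y_1^nq_0\rangle\oplus V',\qquad V'=\bigcap_{m=0}^n\ker(\psi\circ y_1^m).
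\]
Let $h$ multiply $y_1^mq_0$ by $m$, and define it in the same way on each chain of a Jordan basis of $V'$. Then $hy_1-y_1h=y_1$, $h$ kills the vector $q_0$, and $\psi\circ h=n\psi$. So (R5) holds with $\lambda=n$.
\end{proof}

\subsection{Parameters outside $S$}

\begin{prop}\label{prop:nonhalt}
There is an integer $N\ge1$ such that $c_{f_N}=0$ in $\cO(A(\Gamma_\lambda),d\delta)$ for all $d\ge1$ and all $\lambda\in\kk\setminus S$.
\end{prop}

\begin{proof}
By (R3), Proposition \ref{prop:powers} applies to each $y_i$. For a configuration $\mathbf c=(q;m)$ put
\[
U(\mathbf c)=\hat x_1\cdots\hat x_r\ \hat y_1^{[m_1]}\cdots\hat y_r^{[m_r]}\ \hat q .
\]
This product has $2r+1$ factors, so it is a bounded family indexed by $(d,\lambda,\mathbf c)$.

\smallskip
\underline{Claim 1.} \emph{If $\mathbf c'$ denotes the successor of $\mathbf c$, then $U(\mathbf c)\equiv U(\mathbf c')$ as families indexed by $d$, $\lambda$ and all non-halting configurations $\mathbf c$.}

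By (R1) and Proposition \ref{prop:powers}(3), $\hat y_i$ commutes up to congruence with every $\hat y_j^{[m]}$, and $\hat x_i$ does so for $j\ne i$. Here $1\le i,j\le r$. Now let $i$ be the index attached to $q$.

If $m_i>0$, replace $\hat y_i^{[m_i]}$ by $\hat y_i^{[m_i-1]}\hat y_i$, move $\hat y_i$ next to $\hat q$, and apply the first relation in (R2). If $m_i=0$, then $\hat y_i^{[m_i]}=1$. In that case move $\hat x_i$ next to $\hat q$, apply the second relation in (R2), and move $\hat x_i$ back. In both cases, move each new letter $\hat y_j$ to its place and absorb it using Proposition \ref{prop:powers}(2). The result is $U(\mathbf c')$. The number of congruences used, and the number of factors in each product, are bounded in terms of the machine alone. This proves Claim 1.

\smallskip
\underline{Claim 2.} \emph{The family $\hat\xi\,\hat y_1^{[m]}\hat\eta$, indexed by $d\ge1$, $\lambda\notin S$ and $m\in\NN$, is negligible.}

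By (R5) and Proposition \ref{prop:powers}(4),
\[
\lambda\,\hat\xi\hat y_1^{[m]}\hat\eta\equiv\hat\xi\hat h\hat y_1^{[m]}\hat\eta
\equiv\hat\xi\bigl(\hat y_1^{[m]}\hat h+m\hat y_1^{[m]}\bigr)\hat\eta
\equiv m\,\hat\xi\hat y_1^{[m]}\hat\eta .
\]
This settles the indices with $m\ne\lambda$.

If $m=\lambda$, then $m\notin S$. So the machine has an infinite run $\mathbf c_0,\mathbf c_1,\dots$ starting at $\mathbf c_0=(q_0;m\varepsilon_1)$. The clock of $\mathbf c_d$ equals $d$, and $\hat y_r^{[d]}=0$. Hence $U(\mathbf c_d)=0$ and
\[
U(\mathbf c_0)=\sum_{j=0}^{d-1}\bigl(U(\mathbf c_j)-U(\mathbf c_{j+1})\bigr).
\]
All terms belong to the single negligible family of Claim 1, so these sums form a negligible family. By (R4), $\hat\xi\hat y_1^{[m]}\hat\eta\equiv\hat\xi_0U(\mathbf c_0)\hat\eta_0\equiv0$. This proves Claim 2.

\smallskip
By (R4) we have $(1-\hat y_1)\hat p\equiv\hat\eta$. Multiplying by $\adj(1-\hat y_1)$ and using Proposition \ref{prop:powers}(1) gives $\hat p\equiv\sum_{m<d}\hat y_1^{[m]}\hat\eta$. For $\lambda\notin S$, Claim 2 now gives $\hat\xi\hat p\equiv0$, so $\hat w\equiv\hat y_0$. By Lemma \ref{lem:minors}(2) and Proposition \ref{prop:powers}(1),
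\[
\det\hat w\equiv\det\hat y_0\equiv0 .
\]
Thus there is one $N\geq1$ with $\Delta^N\det\hat w\in\fa_{d,\lambda}$ for all $d\ge1$ and $\lambda\notin S$. Since $c_{f_N}=\det(z)\,\Delta^N\det\hat w$, the proposition follows.
\end{proof}

\section{Null cones, separating invariants and base loci}\label{sec6}

We now combine the two preceding propositions with the Virtual First Fundamental Theorem.

\subsection{Undecidability Theorem}

\begin{thm}[Undecidability Theorem]\label{thm:main}
Let $S\subseteq\NN$ be recursively enumerable. There exist a connected linear algebraic group $G$, a finite dimensional vector space $W$, a vector $f\in W$, and representations $\rho_\lambda:G\to GL(W)$ depending polynomially on $\lambda\in\kk$, all defined over $\QQ$, such that
\[
f\text{ lies in the null cone of }\rho_\lambda\quad\Longleftrightarrow\quad\lambda\notin S .
\]
\end{thm}

\begin{proof}
Put $A_\lambda=A(\Gamma_\lambda)$, take $N$ from Proposition \ref{prop:nonhalt}, and let $W$ be the presentation space containing the matrix $f=f_N$ of \eqref{eq:f}.

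We first check the dependence on $\lambda$. The spaces $e_1A_\lambda e_0$ and $e_2A_\lambda e_1$ have the arrows as bases. The only relation involving $\lambda$ is $\xi'h=\lambda z'\xi$, and the path $\xi'h$ occurs in no other relation. So $e_2A_\lambda e_0$ has a basis of paths independent of $\lambda$, and the structure constants of $A_\lambda$ lie in $\QQ[\lambda]$. In this basis $W$ and $f$ do not depend on $\lambda$.

The invertible matrices acting on the columns form the group $GL_{N+1}$. Those acting on the rows have the form
\[
\begin{pmatrix}g_1&0\\ b&g_2\end{pmatrix},\qquad g_1\in\kk^*,\quad g_2\in GL_N,\quad b\in(e_2A_\lambda e_1)^N .
\]
These groups do not depend on $\lambda$ either. Let $G$ be the subgroup of their product defined by $\det g_0=g_1=\det g_2=1$, where $g_0\in GL_{N+1}$. Thus
\[
G=SL_{N+1}\times\bigl(SL_N\ltimes(\kk^N)^{|\cX|+1}\bigr).
\]
Let $\rho_\lambda$ be its action on $W$, with $g_0$ acting by right multiplication by its inverse.

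The quotient of the full group by $G$ is a torus. So the invariant ring of $\rho_\lambda$ is spanned by polynomials $s$ which, under multiplication on both sides, transform by a character $\det(g_0)^{d_0}g_1^{d_1}\det(g_2)^{d_2}$ with $d_i\in\ZZ$. Such an $s$ is homogeneous of degree $(N+1)d_0$.

If $\lambda\in S$, the module $V$ of Proposition \ref{prop:halt} gives an invariant $C_V$ of positive degree with $C_V(f)\ne0$.

Conversely, suppose that $s(f)\ne0$ for some $s$ as above of positive degree. Multiplying the $j$-th row by a scalar and the $j$-th column by its inverse fixes $f$. Hence $d_0=d_1=d_2$, and $s$ has weight $d\delta$ for some $d\ge1$. All three vertices occur as labels, so $s$ extends to a virtual semi-invariant by Proposition \ref{prop:ext}. By Theorem \ref{thm:FFT}, $s(f)=\ell(c_f)$ for a linear functional $\ell$. Therefore $c_f\ne0$ in $\cO(A_\lambda,d\delta)$, and Proposition \ref{prop:nonhalt} shows that $\lambda\in S$.
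\end{proof}

For a connected group, the invariants of any given degree can be computed by linear algebra from the action of the Lie algebra. So in any family of this kind, the natural numbers $\lambda$ for which $f$ lies outside the null cone form a recursively enumerable set. The theorem says that there is no other restriction on this set.

\subsection{Separating invariants}

From now on let $S$ be recursively enumerable but not recursive, and take $G,W,f,\rho_\lambda$ from Theorem \ref{thm:main}.

\begin{cor}\label{cor:sep}
For the representations $\rho_n$, $n\in\NN$, of the fixed group $G$ on the fixed space $W$, the following hold.
\begin{enumerate}
\item No algorithm decides, given $n$, whether $f$ lies in the null cone.
\item No algorithm computes, given $n$, a finite separating set of invariants.
\item No computable function $B$ has the property that, for all $n$, the null cone of $\rho_n$ is defined by homogeneous invariants of degree at most $B(n)$. In particular, no computable function of $n$ bounds the degrees needed for a separating set.
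\end{enumerate}
The same statements hold for a connected solvable group.
\end{cor}

\begin{proof}
Part (1) restates the theorem. A vector lies in the null cone exactly when no invariant separates it from $0$. So an algorithm as in (2) would contradict (1). Given $B$ as in (3), we could compute the homogeneous invariants of degrees $1,\dots,B(n)$ and evaluate them at $f$, again contradicting (1). Finally, a Borel subgroup of $G$ has the same invariants as $G$, since the quotient of $G$ by it is complete and connected.
\end{proof}

\subsection{Stable base loci}

The \emph{stable base locus} of a divisor $D$ on a projective variety is the set of points at which all sections of all positive multiples of $D$ vanish.

\begin{cor}\label{cor:base}
There is no algorithm which, given a smooth rational projective variety $Y$, a divisor $D$ and a point $y\in Y$, all defined over $\QQ$, decides whether $y$ lies in the stable base locus of $D$. This remains true for varieties of one suitable fixed dimension.
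\end{cor}

\begin{proof}
Given $n$, we construct such a triple from $\rho_n$. The group $G$ is generated by finitely many one-parameter groups $G_i$ of elementary row and column operations. Each acts on $W$ as $1+t\nu_i$ with $\nu_i^2=0$. A matrix in the image of $\nu_i$ has at most one nonzero row or at most one nonzero column. The diagonal entries of $f$ are nonzero, since $z'z$ occurs in no relation. Hence $f\notin\im\nu_i$.

In suitable coordinates $u_j,v_j,w_l$, the group $G_i$ acts by $v_j\mapsto v_j+tu_j$ and fixes the other coordinates. Its invariants are generated by the $u_j$, the $w_l$ and the $u_jv_{j'}-u_{j'}v_j$. This is the first fundamental theorem for $SL_2$ combined with the transfer principle \cite{Gr}. So every $G_i$-invariant form of even degree is a polynomial in the quadratic ones. The quadratic invariants generate an ideal sheaf $\mathfrak c_i$ on $\PP(W)$ with zero set $\PP(\im\nu_i)$.

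By effective principalization \cite{BM} we can compute a smooth projective variety $Y$ and a birational morphism $\pi:Y\to\PP(W)$, which is an isomorphism away from these zero sets, such that $\mathfrak c_i\cO_Y=\cO_Y(-F_i)$ for effective divisors $F_i$. Let $H$ be the pullback of a hyperplane, let $F$ be the coefficientwise maximum of the $F_i$, and put
\[
D=2H-F,\qquad y=\pi^{-1}([f]).
\]

The sections of $mD$ are the forms $s$ of degree $2m$ on $W$ whose pullback vanishes along $mF_i$ for every $i$. We claim that the condition for one index $i$ is equivalent to $G_i$-invariance. An invariant form of degree $2m$ lies in $\mathfrak c_i^m$, so it satisfies the condition. Conversely, $2H-F_i$ is globally generated by the quadratic invariants, so its section ring is integral over the subring they generate. A form satisfying the condition therefore has a finite orbit under $G_i$, and is invariant because $G_i$ is connected.

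Thus $H^0(Y,mD)$ is the space of $G$-invariants of degree $2m$. The point $y$ does not lie on $F$. So it is in the stable base locus exactly when $f$ is in the null cone of $\rho_n$, that is, when $n\notin S$. The dimension of $Y$ is $\dim W-1$ for every $n$.
\end{proof}

\begin{rem}
These results leave three questions open. We do not show that finite generation of an invariant ring is undecidable. Our groups contain nontrivial tori, so the case of unipotent groups is not covered. Finally, the proofs of Theorem \ref{thm:FFT} and Proposition \ref{prop:nonhalt} use characteristic zero.
\end{rem}

\end{document}
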